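\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title[Fluctuations of the three-dimensional Ising interface]{Logarithmic variance bounds and Gaussian free field limits for the three-dimensional Ising interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the horizontal interface of the Ising model on $\Z^3$ at an arbitrary temperature below the critical one. We prove that, in a box of side $L$ with Dobrushin boundary conditions, its width is $O(\sqrt{\log L})$. This is the order predicted for the rough phase by the capillary wave theory of Buff--Lovett--Stillinger (1965).

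For the interface between two parallel plates, we prove that height differences have at most logarithmic variance, uniformly in the distance between the plates. In the ergodic states obtained by removing the plates, the height converges to a multiple of the Gaussian free field. Whether the multiple is positive near the critical temperature is a form of the roughening conjecture, which is not settled here.
\end{abstract}
\maketitle

\section{Introduction}

This paper has a main aim and an auxiliary one. The main aim is to prove, for the interface of the three-dimensional Ising model itself, the fluctuation laws that $\nabla\varphi$ random surfaces were introduced to model. These are a logarithmic variance bound, like that of Magazinov and Peled~\cite{MP} for convex potentials, and a Gaussian free field limit. The auxiliary aim is a statement on reflection positive height functions, which reduces both laws to one local estimate on the interface.

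\subsection{Fluctuations of the Ising interface}\label{sec:results}
Write the vertices of $\Z^3$ as $(x,z)$, with $x\in\Z^2$ and height $z\in\Z$. The Ising model gives $\sigma:\Z^3\to\{-1,1\}$ the formal weight $\exp(\beta\sum_{v\sim w}\sigma(v)\sigma(w))$. Throughout, $\beta$ is any number above the critical value $\beta_c$, and $m^*>0$ is the spontaneous magnetization. Constants in statements on the Ising model may depend on $\beta$.

Let $\Lambda_L=\{-L,\dots,L\}^2\times\{-L+1,\dots,L\}$. Let $\langle\cdot\rangle_L^\pm$ be the Ising measure in $\Lambda_L$ with Dobrushin boundary conditions, that is, with $\sigma(x,z)=\sgn(z-\frac12)$ outside $\Lambda_L$.

\begin{thm}[Width of the interface]\label{thm:width}
Let $\beta>\beta_c$ and $\delta>0$. There exists $K$ such that, for all $L\ge2$ and all $(x,z)\in\Lambda_L$ with $z\ge K\sqrt{\log L}$,
\[
\langle\sigma(x,z)\rangle_L^\pm=-\langle\sigma(x,1-z)\rangle_L^\pm\ge m^*-\delta .
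\]
\end{thm}

For the finer results we place the interface between two plates. Fix the spins to $+1$ for $z>M$ and to $-1$ for $z\le-M$. Let $\nu_M$ be the maximal Gibbs measure in the remaining slab, obtained as the limit of plus lateral boundary conditions. The \emph{height of the interface} over $x$ is
\begin{equation}\label{eq:height}
h(x):=\text{the smallest $a\in\{-M,\dots,M\}$ minimizing }\sum_{-M<z\le a}\sigma(x,z).
\end{equation}
Thus $h(x)$ is the position of the step in the step function that best fits the column over $x$. Lemma~\ref{lem:key} shows that the column has magnetization $-m^*$ or less below this point and $m^*$ or more above it, up to small errors.

A \emph{test function} is a finitely supported $f:\Z^2\to\R$ with $\sum_xf(x)=0$. We write $h(f)=\sum_xf(x)h(x)$, $\hat f(k)=\sum_xf(x)e^{-ik\cdot x}$ and
\[
\|f\|_{-1}^2:=\int_{[-\pi,\pi]^2}\frac{|\hat f(k)|^2}{4-2\cos k_1-2\cos k_2}\,\frac{dk}{(2\pi)^2}.
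\]
This is the variance that $h(f)$ would have if $h$ were the lattice Gaussian free field. Recall that $\|\one_x-\one_0\|_{-1}^2\sim\frac1\pi\log|x|$ as $|x|\to\infty$.

\begin{thm}[Variance bound]\label{thm:variance}
Let $\beta>\beta_c$. There exist $C,c>0$ such that, for every $M\ge1$, every test function $f$ and every $t>0$,
\[
\nu_M\big(h(f)^2\big)\le C\|f\|_{-1}^2,\qquad \nu_M\big(|h(e_1)-h(0)|\ge t\big)\le Ce^{-ct^{1/8}} .
\]
In particular, $\nu_M\big((h(x)-h(y))^2\big)\le C\log(1+|x-y|)$ for all $x,y\in\Z^2$.
\end{thm}

The laws of $(h(x)-h(0))_{x\in\Z^2}$ under $\nu_M$ are therefore tight. We call a subsequential limit as $M\to\infty$ an \emph{interface state}. Its increments are stationary, so it has an ergodic decomposition.

\begin{thm}[Scaling limit]\label{thm:gff}
Let $\beta>\beta_c$ and consider any interface state. For almost every ergodic component there exists $\chi\in[0,\infty)$ such that the following hold under that component.
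\begin{enumerate}
\item[(i)] For every smooth compactly supported $F:\R^2\to\R$ with $\int F=0$, as $N\to\infty$,
\[
\int F(x)\,h(\lfloor Nx\rfloor)\,dx\ \Longrightarrow\ \mathcal N\Big(0,\ \frac{\chi}{2\pi}\iint F(x)F(y)\log\frac1{|x-y|}\,dx\,dy\Big).
\]
That is, $h(\lfloor N\cdot\rfloor)$ converges to $\sqrt\chi$ times the whole-plane Gaussian free field.
\item[(ii)] As $|x|\to\infty$, $(h(x)-h(0))/\sqrt{\log|x|}\Longrightarrow\mathcal N(0,\chi/\pi)$.
\end{enumerate}
The variances converge as well.
\end{thm}

\subsection{Reflection positive height functions}
Let $h:\Z^2\to\R$ be a random function defined up to an additive constant. We say that $h$ is \emph{reflection positive} in a line, with reflection $\theta$, if $\E[F\cdot\theta F]\ge0$ for every bounded function $F$ of the differences of $h$ in one of the two closed half-planes. We call $h$ \emph{admissible} if it has the following properties.
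\begin{enumerate}
\item[(A1)] Its law is invariant under all symmetries of $\Z^2$, $V:=\E(h(e_1)-h(0))^2$ is finite, and $\liminf_n\frac1n\E(h(ne_1)-h(0))^2=0$.
\item[(A2)] It is reflection positive in the lines $x_1=0$, $x_1=\frac12$ and $x_1=x_2$.
\item[(A3)] On some larger probability space there are fields $H_0=h,H_1,H_2,\dots$, defined up to one common constant and with square integrable differences. Their joint law is invariant under translations and under $x_1\mapsto-x_1$, and
\[
\E[H_n(x+e_1)-H_{n+1}(x)\mid\F_{x_1}]=0,
\]
where $\F_t$ is generated by the differences $H_n(x)-H_m(y)$ with $x_1,y_1\le t$.
\end{enumerate}
One should think of $H_n(x)$ as the prediction of $h(x+ne_1)$ from the past. Condition (A3) is a form of the Markov property that survives weak limits.

\begin{prop}\label{prop:general}
Let $h$ be admissible.
\begin{enumerate}
\item[(i)] There is an absolute constant $C$ such that $\E\,h(f)^2\le CV\|f\|_{-1}^2$ for all test functions $f$.
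\item[(ii)] For almost every ergodic component there exists $\chi\in[0,\infty)$ with the following property. If $f_N$ are test functions with $\|f_N\|_{-1}\to1$ and $\|f_N\|_2\to0$, then $h(f_N)\Rightarrow\mathcal N(0,\chi)$ and $\E\,h(f_N)^2\to\chi$ under that component.
\end{enumerate}
\end{prop}

\subsection{Discussion and Background}
Capillary wave theory~\cite{BLS,We} treats the boundary between two phases as a Gaussian surface, and predicts a width of order $\sqrt{\log L}$ in three dimensions. Rigorous work has mostly concerned effective models, in which the interface is a graph with a gradient energy by assumption. Variance bounds for such models start with Brascamp--Lieb--Lebowitz~\cite{BLL}, and were extended beyond uniform convexity in~\cite{MP,Se}. Gaussian free field limits are proved in~\cite{NS,BS,BCS}, among other works. These results do not apply to the Ising interface, which has overhangs and interacts with itself through the bulk.

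For the Ising model, Dobrushin~\cite{Do} proved that the interface is rigid at low temperature; see~\cite{GL} for finer results there. Van Beijeren~\cite{vB} proved rigidity for all $\beta$ above the planar critical value $0.4406\ldots$. Simulations~\cite{HMP} indicate that the interface is rough for $\beta$ between $\beta_c\approx0.2217$ and $0.4075$, and there Theorems~\ref{thm:width} and~\ref{thm:variance} should give the true order. In that range we know of no earlier bound on the width beyond the $o(L)$ provided by the Wulff construction~\cite{Bo99,CP}. Two recent works treat other regimes. Jiang and Lang~\cite{JL} prove that there is no roughening transition on $\Z^d$ for $d\ge4$. Laslier and Lubetzky~\cite{LL} obtain Gaussian free field limits for tilted interfaces at low temperature.

We do not prove that $\chi>0$ for any $\beta$, nor that the interface state is unique. The scaling limit is proved in the whole plane only. In the box $\Lambda_L$ we obtain only Theorem~\ref{thm:width}.

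Our argument starts from the fact that the height~\eqref{eq:height} is read from a single column. It therefore inherits reflection positivity in all vertical mirrors, including the diagonal ones. What must be shown is that its increments are of order one, uniformly in $M$ and for every $\beta>\beta_c$. We do this with chessboard estimates~\cite{FILS} on all dyadic scales. The periodic patterns that they produce are excluded using Gaussian domination~\cite{FSS} and the coarse graining of Pisztora and Bodineau~\cite{Pi,Bo05,Bo06}. Reflection positivity was applied to rigid interfaces at low temperature by Shlosman--Vignaud~\cite{SV} and Adhikari--Gheissari--Peled~\cite{AGP}.

The proof of Proposition~\ref{prop:general} draws on several known ideas. Part (i) adapts the sliding-scale infrared bound of Aizenman and Duminil-Copin~\cite{ADC}. Qiu~\cite{Qiu} recently deduced rotational invariance of two-point functions from axial and diagonal mirrors. Spectral representations and reflection positivity enter the free field limits of~\cite{DKLM,OAI}. Our martingale approximation is that of Kipnis and Varadhan~\cite{KV}.

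\subsection{Reader's guide}
Section~\ref{sec:general} proves Proposition~\ref{prop:general} and makes no reference to the Ising model. Section~\ref{sec:prelim} collects the reflection inequalities and the coarse graining, and shows that a layer of plus phase forces plus phase above it. Section~\ref{sec:proofs} proves the key Lemma~\ref{lem:key} on the local structure of the interface, and deduces the three theorems from it.

\section{Proof of the results on reflection positive height functions}\label{sec:general}

Throughout this section $h$ is admissible.

\subsection{The infrared bound}
Since $h$ has stationary increments, there is a measure $\mathsf S$ on $(\R/2\pi\Z)^2\setminus\{0\}$ with $\E\,h(f)^2=\int|\hat f|^2d\mathsf S$. (A random slope is excluded by (A1).) The field $\tilde h(i,j):=h(i+j,i-j)$ has a spectral measure $\tilde{\mathsf S}$, which is the image of $\mathsf S$ under $k\mapsto(k_1+k_2,k_1-k_2)$, restricted to non-zero momenta.

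For a field $g$ and a finitely supported $u:\Z\to\R$, write $g_t(u)=\sum_yu(y)g(t,y)$. Put
\[
w(t):=2-2\cos t,\qquad K_\lambda(t):=\frac1{|1-\lambda e^{it}|^2}=\frac1{(1-\lambda)^2+\lambda w(t)} .
\]

\begin{lem}\label{lem:spectral}
Let $g$ be $h$ or $\tilde h$. There is a measure $\rho(d\lambda,dp)$ on $[0,1)\times[-\pi,\pi)$, with $\mu:=(1-\lambda^2)\rho$ finite, such that
\begin{equation}\label{eq:cov}
\E\big[(g_a-g_b)(u)\,(g_c-g_d)(u')\big]=\int\big(\lambda^{|a-c|}-\lambda^{|a-d|}-\lambda^{|b-c|}+\lambda^{|b-d|}\big)\,\hat u(p)\overline{\hat u'(p)}\,d\rho .
\end{equation}
Hence, on $\{k_1\ne0\}$, the spectral measure of $g$ is $\frac{dk_1}{2\pi}\int_\lambda K_\lambda(k_1)\,\mu(d\lambda,dk_2)$.
\end{lem}

\begin{proof}
In both cases $g(t,y)$ is reflection positive in the lines $t=0$ and $t=\frac12$. For $\tilde h$ these are the diagonals $x_1+x_2=0$ and $x_1+x_2=1$. Let $Y_t(y)=g(t+1,y)-g(t,y)$, and let $\theta$ be the reflection in $t=0$. On the span of the $Y_t(y)$ with $t\ge0$, the form $(F,G)=\E[\theta F\cdot G]$ is positive semidefinite. The shift in $y$ is unitary for this form. The shift $\tau$ in $t$ is symmetric and non-negative, and it is a contraction because $(F,\tau^nF)$ is bounded and log-convex in $n$. The joint spectral measure $\rho'$ of $Y_0(0)$ satisfies
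\[
-\E[Y_{-1}(0)Y_t(y)]=\int\lambda^te^{ipy}\,d\rho',\qquad t\ge0 .
\]
It follows that
\[
\frac1n\E\,(g_n-g_0)(u)^2\ \searrow\ \E\,(g_1-g_0)(u)^2-2\int\frac{|\hat u|^2}{1-\lambda}\,d\rho' .
\]
The limit is zero by (A1). So $\rho:=\rho'/(1-\lambda)^2$ satisfies~\eqref{eq:cov} for unit increments, and then for all increments by summation. The last assertion holds because $(1-\lambda^2)K_\lambda$ has Fourier coefficients $\lambda^{|n|}$.
\end{proof}

The next lemma implies Proposition~\ref{prop:general}(i).

\begin{lem}\label{lem:infrared}
$\mathsf S$ has a density $S$ with respect to $dk/(2\pi)^2$. It is continuous for $0<\|k\|_\infty<\pi$, and $S(k)\le CV/|k|^2$.
\end{lem}

\begin{proof}
For $0<t\le\pi$ we have $0\le-K_\lambda'(t)\le\frac2tK_\lambda(t)$. Both $\mathsf S$ and $\tilde{\mathsf S}$ are even in each coordinate and symmetric in the two coordinates. By Lemma~\ref{lem:spectral}, away from the axes they satisfy these differential inequalities in each variable, in the sense of distributions. By mollification they have continuous densities $S,\tilde S$ there, and
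\begin{equation}\label{eq:harnack}
S(t',p)\le S(t,p)\le(t'/t)^2S(t',p),\qquad0<t\le t'\le\pi .
\end{equation}
The same holds in the second variable, and for $\tilde S$.

Thus $\mathsf S$ is absolutely continuous off the axes and also off the diagonals, hence everywhere. Moreover
\begin{equation}\label{eq:alias}
2\tilde S(k_1+k_2,k_1-k_2)=S(k)+S(k+(\pi,\pi)),
\end{equation}
which gives the continuity of $S$ across the axes. For $|p|\le\pi/4$,
\[
S(\tfrac\pi2,p)\le2\tilde S(\tfrac\pi2+p,\tfrac\pi2-p)\le2\tilde S(\tfrac\pi4,\tfrac\pi4)\le C\,\tilde{\mathsf S}\big([\tfrac\pi8,\tfrac\pi4]^2\big)\le C\,\E\big(h(1,1)-h(0)\big)^2\le CV .
\]
By monotonicity this bound holds for all $p$. Now~\eqref{eq:harnack} gives $S(k)\le CV/k_1^2$, and by symmetry $S(k)\le CV/k_2^2$.
\end{proof}

From now on $\rho$ and $\mu$ refer to $g=h$. Since $K_\lambda(\pi/2)\ge\frac12$, we can write $\mu=\mu_p(d\lambda)\frac{dp}{2\pi}$, where $\mu_p$ has mass at most $CV$ and
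\begin{equation}\label{eq:mixture}
S(t,p)=\int K_\lambda(t)\,\mu_p(d\lambda),\qquad t\ne0 .
\end{equation}
This holds for $p$ outside a null set, which we ignore. A formula of the same form holds for $\tilde S$.

\subsection{The spectral density near the origin}

\begin{lem}\label{lem:origin}
The limit $\chi:=\lim_{k\to0}|k|^2S(k)$ exists.
\end{lem}

\begin{proof}
By~\eqref{eq:harnack} and continuity, $t^2S(t,0)$ is non-decreasing. Let $\chi$ be its limit as $t\searrow0$. Let $\kappa_n\searrow0$. The functions $\kappa_n^2S(\kappa_nk)$ are bounded by $CV/|k|^2$. They are asymptotically equicontinuous on compact subsets of $\R^2\setminus\{0\}$. Off the axes this follows from~\eqref{eq:harnack}. Off the diagonals it follows from the same inequality for $\tilde S$, because the last term in~\eqref{eq:alias} is bounded near $k=0$. So it suffices to show that every locally uniform limit $s$ equals $\chi/|k|^2$. We know that $s(t,0)=s(0,t)=\chi/t^2$.

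By~\eqref{eq:mixture}, $S(t,p)$ is a Stieltjes function of $w(t)$. Pointwise limits of Stieltjes functions are Stieltjes functions~\cite[Chapter 2]{SSV}. As $s$ vanishes at infinity, for each $p>0$ there is a positive measure $m_p$ with
\begin{equation}\label{eq:stieltjes}
s(t,p)=\int_{[0,\infty)}\frac{m_p(dE)}{t^2+E}.
\end{equation}
Likewise $\tilde s(a,b):=s(\frac{a+b}2,\frac{a-b}2)$ has such a representation in each of its variables.

We claim that $m_p$ is supported on $[p^2,\infty)$. The argument is an instance of the flat tube theorem of Malgrange and Zerner. Let $\Phi(u,v)=e^{-u^2-v^2}\tilde s(e^u,e^v)$. For real $v$, this extends analytically in $u$ to the strip $|\operatorname{Im}u|<\pi/2$, where
\[
|\tilde s(e^u,e^v)|\le\frac{\tilde s(e^{\operatorname{Re}u},e^v)}{\cos(\operatorname{Im}u)}\le\frac{CVe^{-\operatorname{Re}u-v}}{\cos(\operatorname{Im}u)} .
\]
The same holds with $u$ and $v$ exchanged. Shifting one contour at a time gives $|\hat\Phi(\xi)|\le C_ce^{-c\|\xi\|_\infty}$ for every $c<\pi/2$. By Fourier inversion, $\Phi$ extends analytically to $|\operatorname{Im}u|+|\operatorname{Im}v|<\pi/2$. For complex $t$ with $|t|<p$ we have $|\arg(p+t)|+|\arg(p-t)|<\pi/2$. Hence the even function $s(t,p)=\tilde s(p+t,p-t)$ extends analytically to the disc $|t|<p$. The claim follows by Stieltjes inversion.

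By the claim and~\eqref{eq:stieltjes}, $(t^2+p^2)s(t,p)$ is non-decreasing in $t\ge0$. It equals $\chi$ at $t=0$. For $t>p$,
\[
s(t,p)=\tilde s(t+p,t-p)\le\tilde s(t-p,t-p)=\frac{\chi}{(t-p)^2},
\]
so the limit of $(t^2+p^2)s(t,p)$ as $t\to\infty$ is at most $\chi$. Hence $(t^2+p^2)s(t,p)=\chi$ for all $t$.
\end{proof}

Let $D(k):=1-e^{-|k_2|+ik_1}$. On $[-\pi,\pi]^2$ the ratio $|D(k)|/|k|$ is bounded above and below, and it tends to $1$ at the origin.

\begin{lem}\label{lem:mu}
As $p\to0$, $\mu_p$ converges weakly to a measure $\mu_0$ on $[0,1]$ with $\mu_0(\{1\})=\chi$. Moreover, for every continuous function $W$,
\begin{equation}\label{eq:cross}
\lim_{k\to0}\int\frac{D(k)\,W(\lambda,k_1)}{1-\lambda e^{ik_1}}\,\mu_{k_2}(d\lambda)=\chi\,W(1,0),
\end{equation}
and the integral is bounded in $k$.
\end{lem}

\begin{proof}
Any limit point $\mu_0$ satisfies $S(t,0)=\int K_\lambda(t)\,d\mu_0$ for $0<t<\pi$. This determines $\mu_0$, and $\mu_0(\{1\})=\lim_{t\to0}w(t)S(t,0)=\chi$.

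Fix $\zeta>0$ and, for small $p$, choose $t$ with $w(t)=\zeta p^2$. By~\eqref{eq:mixture} and Lemma~\ref{lem:origin},
\[
\int\frac{\mu_p(d\lambda)}{(1-\lambda)^2/p^2+\lambda\zeta}\longrightarrow\frac{\chi}{1+\zeta}\qquad(p\to0).
\]
By the continuity theorem for Stieltjes transforms, there are sets $A_p$ on which $1-\lambda=(1+o(1))|p|$ uniformly, with $\mu_p(A_p)\to\chi$. On $A_{k_2}$ the ratio $D(k)/(1-\lambda e^{ik_1})$ tends to $1$ uniformly. So $A_{k_2}$ contributes $\chi W(1,0)$ to~\eqref{eq:cross}, and contributes $\chi$ to $|D|^2S=\int|D|^2K_\lambda\,d\mu_{k_2}$. Since $|D|^2S\to\chi$, the complement of $A_{k_2}$ contributes $o(1)$ to the latter integral. By the Cauchy--Schwarz inequality it also contributes $o(1)$ to~\eqref{eq:cross}. The same inequality gives the boundedness.
\end{proof}

\subsection{The central limit theorem}
We use the following theorem of McLeish~\cite{McL}. Suppose that an array of martingale differences satisfies $\E\max_t\Delta_t^2\to0$, and that $\sum_t\Delta_t^2$ converges in probability to a constant $s$. Then $\sum_t\Delta_t\Rightarrow\mathcal N(0,s)$. Below, $\tau$ is the translation by $e_1$.

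\begin{lem}\label{lem:ergodic}
Almost every ergodic component of $h$ is admissible. If $h$ is admissible and ergodic, then it is ergodic under $\tau$ alone.
\end{lem}

\begin{proof}
Let $A$ be a $\tau$-invariant event for $h$, and let $\theta$ be the reflection in $x_1=0$ or in $x_1=x_2$. Approximate $A$ by cylinder events and translate them. This shows that $A$ is determined, up to null sets, by $h$ on either side of the mirror. The same is then true of $\theta A$. The function $G=\one_A-\one_{\theta A}$ satisfies $\theta G=-G$, so (A2) gives $\E G^2\le0$. Thus $A$ is invariant under both reflections, and therefore under all symmetries of $\Z^2$. This proves the second assertion.

It also follows that conditioning on $A$ preserves the invariance properties in (A1) and (A3). It preserves (A2), as one sees by applying (A2) to $F\one_A$. It preserves the identity in (A3), since $A\in\F_t$ for all $t$. Each of these properties amounts to countably many linear identities or inequalities. They therefore hold for almost every conditional law given the invariant $\sigma$-field of $h$. The moment conditions pass to the components by Fatou's lemma.
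\end{proof}

Assume from now on that $h$ is ergodic. Let $\mathcal H$ be the closed span in $L^2$ of the differences $H_n(0,y)-H_m(0,y')$, and set $TF=\E[\tau F\mid\F_0]$. By (A3), $T$ is a contraction of $\mathcal H$ and $\E[\tau^tF\mid\F_0]=T^tF$. It is self-adjoint, by invariance under $x_1\mapsto1-x_1$.

Let $v=\sum_yu(y)(H_1(0,y)-h(0,y))\in\mathcal H$. Then $\E[(h_{t+1}-h_t)(u)\mid\F_0]=T^tv$ for $t\ge0$. The reflection in $x_1=0$ fixes $\mathcal H$, so by~\eqref{eq:cov},
\[
\langle v,T^tv\rangle=\E[(h_{-1}-h_0)(u)\,T^tv]=\E[(h_{-1}-h_0)(u)\,(h_{t+1}-h_t)(u)]=\int\lambda^t(1-\lambda)^2|\hat u|^2d\rho .
\]
Summing over $t$ and polarizing gives, for $j,n\ge0$,
\begin{equation}\label{eq:prediction}
\E\Big[\E[(h_j-h_0)(u)\mid\F_0]\;\E[(h_n-h_0)(u')\mid\F_0]\Big]=\int(1-\lambda^j)(1-\lambda^n)\,\hat u\,\overline{\hat u'}\,d\rho .
\end{equation}

\begin{lem}\label{lem:KV}
Let $c:\Z\to\R$ be finitely supported with zero sum, and let $Y_t=h_t(c)$. Let $u_N\in\ell^2(\Z)$ satisfy $\|u_N\|_2=1$ and $\|\nabla u_N\|_2\to0$. Then $\sum_tu_N(t)Y_t$ converges in law to a centered Gaussian variable, and its variance converges to that of the limit.
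\end{lem}

\begin{proof}
We follow~\cite{KV}. By~\eqref{eq:mixture}, the spectral measure $\rho_Y$ of $Y_0\in\mathcal H$ for $T$ is the $\lambda$-marginal of $|\hat c|^2\rho$. By Lemma~\ref{lem:infrared},
\[
\int\frac{1+\lambda}{1-\lambda}\,d\rho_Y=\int|\hat c(p)|^2S(0+,p)\frac{dp}{2\pi}<\infty .
\]
Let $F_m=\sum_{0\le j<m}T^jY_0$ and $\zeta^m_t=\tau^tF_m-\tau^{t-1}TF_m$. The $\zeta_t^m$ are stationary martingale differences, and
\[
Y_t=\zeta^m_t+(\tau^{t-1}-\tau^t)TF_m+\tau^tT^mY_0 .
\]
Multiply by $u_N(t)$ and sum over $t$. The sequence $\tau^tTF_m$ has a bounded spectral density, so the middle term has $L^2$ norm at most $C_m\|\nabla u_N\|_2$. The last term has squared norm at most $\int\lambda^{2m}\frac{1+\lambda}{1-\lambda}d\rho_Y$. Also $\|\zeta_0^m-\zeta_0^{m'}\|^2=\int(\lambda^m-\lambda^{m'})^2\frac{1+\lambda}{1-\lambda}d\rho_Y$, so $\zeta^m$ has a limit $\zeta$ in $L^2$. Hence $\sum_tu_N(t)(Y_t-\zeta_t)\to0$ in $L^2$.

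The probability weights $u_N^2$ are asymptotically shift invariant. So $\sum_tu_N(t)^2\zeta_t^2\to\E[\zeta_0^2\mid\mathcal I]$ in $L^1$, where $\mathcal I$ is the $\tau$-invariant $\sigma$-field of $(H_n)$. Since $\mathcal I\subset\F_t$ for all $t$, the approximation above with uniform weights gives
\[
\E[\zeta_0^2\mid\mathcal I]=\lim_N\E\big[N^{-1}(Y_1+\dots+Y_N)^2\mid\mathcal I\big].
\]
The right-hand side is constant by Lemma~\ref{lem:ergodic}. Finally $\|u_N\|_\infty\to0$, so McLeish's theorem applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}(ii)]
By Lemma~\ref{lem:ergodic} we may assume that $h$ is ergodic. Write $f=f_N$, and define the real function $\psi\in\ell^2(\Z^2)$ by $\hat\psi=\hat f/D$. The hypotheses imply $\|\psi\|_2\to1$ and $\|\nabla\psi\|_2\to0$, so $|\hat\psi|^2dk/(2\pi)^2$ tends to the unit mass at the origin. In particular $\E\,h(f)^2\to\chi$.

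Fix $n\ge1$, and write $\psi_t=\psi(t,\cdot)$ and
\[
X_t(u)=(h_{t+n}-h_t)(u),\qquad X_t=X_t(\psi_t),\qquad\Delta_t=X_t-\E[X_t\mid\F_t].
\]
These are well defined, since $\E X_t(u)^2\le CVn\|u\|_2^2$ by~\eqref{eq:cov}. For each residue $a$ modulo $n$, the $\Delta_t$ with $t\equiv a$ are martingale differences.

\smallskip\noindent\emph{Step 1: martingale approximation.}
By~\eqref{eq:cov}, \eqref{eq:prediction} and Lemma~\ref{lem:mu}, as $N\to\infty$,
\begin{equation}\label{eq:moments}
\frac1n\sum_t\E\Delta_t^2\to\int\frac{1-\lambda^{2n}}{n(1-\lambda^2)}\,d\mu_0,\qquad\frac1n\sum_t\E(X_t-\Delta_t)^2\to\int\frac{(1-\lambda^n)^2}{n(1-\lambda^2)}\,d\mu_0 .
\end{equation}
Integrands are extended to $\lambda=1$ by continuity. As $n\to\infty$, these two limits tend to $\chi$ and to $0$.

Next, $h(f)$ differs from $\sum_{j\ge1}(h_{t+j}-h_t)(f(t+j,\cdot))$ by an $\F_t$-measurable variable. By~\eqref{eq:cov} and~\eqref{eq:prediction},
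\[
\E[(h_{t+j}-h_t)(u)\,\Delta_t]=\int(\lambda^{|n-j|}-\lambda^{n+j})\,\hat u\,\overline{\hat\psi_t}\,d\rho .
\]
With $W(\lambda,k_1)=\sum_{j=1}^n\lambda^{n-j}e^{ijk_1}$ we have
\[
\sum_{j\ge1}(\lambda^{|n-j|}-\lambda^{n+j})e^{ijk_1}=\frac{(1-\lambda^2)W(\lambda,k_1)}{1-\lambda e^{ik_1}} .
\]
Parseval's identity and~\eqref{eq:cross} now give
\[
\sum_t\E[h(f)\Delta_t]=\int|\hat\psi(k)|^2\int\frac{D(k)W(\lambda,k_1)}{1-\lambda e^{ik_1}}\,\mu_{k_2}(d\lambda)\,\frac{dk}{(2\pi)^2}\longrightarrow n\chi .
\]
Expanding the square and using~\eqref{eq:moments}, we conclude that
\begin{equation}\label{eq:approx}
\lim_{n\to\infty}\lim_{N\to\infty}\frac1n\sum_{a=0}^{n-1}\bigg[\E\Big(h(f)-\sum_{t\equiv a}\Delta_t\Big)^2+\sum_{t\equiv a}\E(X_t-\Delta_t)^2\bigg]=0 .
\end{equation}

\smallskip\noindent\emph{Step 2: quadratic variation.}
Let $b_n=\int\frac{2(1-\lambda^n)}{1-\lambda^2}d\mu_0$, so that $b_n/n\to\chi$. We claim that for fixed $n$ and $a$, as $N\to\infty$,
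\begin{equation}\label{eq:qv}
\sum_{t\equiv a}X_t^2\to\frac{b_n}n\quad\text{in }L^1,\qquad\E\max_tX_t^2\to0 .
\end{equation}
Call $t$ \emph{smooth} if $\psi_t\neq0$ and $\|\nabla\psi_t\|_2\le\|\nabla\psi\|_2^{1/2}\|\psi_t\|_2$. The sum of $\|\psi_t\|_2^2$ over the other $t$ is at most $\|\nabla\psi\|_2$, so those $t$ are negligible.

Fix $J$, and let $u_N=\psi_t/\|\psi_t\|_2$ for any choice of smooth $t=t_N$. Apply Lemma~\ref{lem:KV} with the two coordinates of $\Z^2$ exchanged. It shows that $(X_{jn}(u_N))_{0\le j<J}$ converges, in law and with its second moments, to a stationary Gaussian sequence $(Z_j)$. By~\eqref{eq:cov}, $\E Z_0^2=b_n$ and, for $j\ge1$,
\[
\E Z_0Z_j=-\int\lambda^{(j-1)n}\frac{(1-\lambda^n)^2}{1-\lambda^2}\,d\mu_0 .
\]
This tends to zero as $j\to\infty$, so $\epsilon_J:=\E|J^{-1}\sum_{j<J}Z_j^2-b_n|\to0$. As the choice of $t_N$ was arbitrary, stationarity gives
\[
\limsup_{N\to\infty}\sum_t\E\Big|\frac1J\sum_{j<J}X_{t+jn}(\psi_t)^2-b_n\|\psi_t\|_2^2\Big|\le\epsilon_J .
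\]
Since $\|\nabla\psi\|_2\to0$, we may replace $X_{t+jn}(\psi_t)$ by $X_{t+jn}$ here. For the same reason $\sum_{t\equiv a}\|\psi_t\|_2^2\to1/n$ and $\max_t\|\psi_t\|_2\to0$. Summing over $t\equiv a$ and letting $J\to\infty$ proves the first part of~\eqref{eq:qv}. The variables $X_0(u_N)^2$ are uniformly integrable for every choice of $t_N$. This gives Lindeberg's condition for $(X_t)$, and hence the second part.

\smallskip\noindent\emph{Step 3: conclusion.}
By~\eqref{eq:approx} and~\eqref{eq:qv}, we can let $n=n_N\to\infty$ slowly and choose $a=a_N$ so that $h(f)-\sum_{t\equiv a}\Delta_t\to0$ in $L^2$, $\sum_{t\equiv a}\Delta_t^2\to\chi$ in $L^1$, and $\E\max_{t\equiv a}\Delta_t^2\to0$. McLeish's theorem completes the proof.
\end{proof}

\section{Ising model preliminaries}\label{sec:prelim}

For Theorem~\ref{thm:width} we need a weak gravitational field. For $\eps\ge0$, let $\nu_{M,\eps}$ be the maximal Gibbs measure in the slab with the extra weight $\exp(\eps\sum\sgn(z-\frac12)\sigma(x,z))$. Thus $\nu_{M,0}=\nu_M$.

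\subsection{Reflections}

\begin{lem}\label{lem:markov}
The measure $\nu=\nu_{M,\eps}$ is invariant under the symmetries of $\Z^2$ and reflection positive in $x_1=\frac12$, and $\nu(\sigma(x,z))$ is non-decreasing in $z$. Let $\ell\subset\Z^2$ be a lattice line parallel to an axis or a diagonal. Given the columns over $\ell$, the columns on its two sides are independent. Consequently, if $\theta$ is the reflection in $\ell$ and $F$ depends on one closed side, then
\begin{equation}\label{eq:rp}
\nu(F\cdot\theta F)\ge\nu(F)^2 .
\end{equation}
\end{lem}

\begin{proof}
The measure $\nu$ is the limit of the plus measures $\nu^+_B$ along any exhaustion $B\uparrow\Z^2$. Taking $B$ symmetric gives the invariance and, by~\cite{FILS}, reflection positivity through bonds. The plates act as infinite fields, so the total field is non-decreasing in $z$. Monotonicity in $z$ then follows from the FKG inequality.

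The conditional independence is the global Markov property~\cite{Fo}, and we recall its proof. Let $F$ be local, increasing and supported on one side of $\ell$. Let $G_B$ be its conditional expectation under $\nu^+_B$ given the other closed side. Then $G_B$ is an increasing function of the columns over $\ell$, and it decreases to some $G$ as $B\uparrow\Z^2$. The corresponding conditional expectation under $\nu$ is at most $G$. On the other hand, $\nu(F)=\lim\nu_B^+(G_B)\ge\nu(G)$. So that conditional expectation equals $G$. Finally, $\nu(F\cdot\theta F)$ is the second moment of the conditional expectation of $F$ given the columns over $\ell$, which gives~\eqref{eq:rp}.
\end{proof}

The next lemma uses horizontal mirrors, following van Beijeren~\cite{vB} and Messager--Miracle-Sol\'e~\cite{MM}. For finite $B\subset\Z^2$, let $\nu^B$ be the measure in the part of the slab over $B$, with the plates, the field $\eps$ and free lateral boundary conditions. Let $\langle\cdot\rangle^\pm_{L,\eps}$ be the Dobrushin measure in $\Lambda_L$ with the same field.

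\begin{lem}\label{lem:fold}
\begin{enumerate}
\item[(i)] For $1\le z\le M$ we have $\nu^B\big(\exp(-2\eps\sum_{x\in B}\sigma(x,z))\big)\le1$.
\item[(ii)] Let $M=L$ and $B\supset\{-L,\dots,L\}^2$. If $(x,z)\in\Lambda_L$ and $z\ge1$, then $\nu^B(\sigma(x,z))\le\langle\sigma(x,z)\rangle^\pm_{L,\eps}$.
\end{enumerate}
\end{lem}

\begin{proof}
Given a horizontal mirror $v\mapsto\bar v$, put $s_v=\frac12(\sigma(v)+\sigma(\bar v))$ and $t_v=\frac12(\sigma(v)-\sigma(\bar v))$ for $v$ on or above it. Exactly one of $s_v,t_v$ is non-zero, and
\[
\sigma(v)\sigma(w)+\sigma(\bar v)\sigma(\bar w)=2(s_vs_w+t_vt_w).
\]

(i) Use the mirror at height $z$. Move the upper plate to the mirror image of the lower one, and put a large positive field on the spins set free. We recover $\nu^B$ as this field tends to infinity. Given $t$, the non-zero $s_v$ form a ferromagnet with non-negative fields, equal to $\eps$ on the mirror. The conditional expectation in question is a ratio of partition functions, in whose numerator the fields on the mirror have changed sign. It is at most $1$ by Griffiths' first inequality.

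(ii) Use the mirror at height $\frac12$. By symmetry $\nu^B(\sigma(v))=\nu^B(t_v)$. The fields, including those due to the plates, act only on $t$ and are non-negative. The Dobrushin measure is obtained by raising them to infinity outside $\Lambda_L$. So it suffices to show that $\operatorname{Cov}(t_v,t_w)\ge0$ for all non-negative fields on $t$.

Up to single-site factors, the set $A=\{v:t_v\ne0\}$ has weight $Z_AZ'_{A^c}$, where $Z$ and $Z'$ are the partition functions of $t$ and $s$. Both are log-supermodular in the vertex set, by Griffiths' second inequality. So $A$ satisfies the FKG inequality. Griffiths' inequalities also show that $\operatorname{Cov}(t_v,t_w\mid A)\ge0$ and that $\E[t_v\mid A]$ increases with $A$. The claim follows.
\end{proof}

\subsection{Coarse graining}
We use the random-cluster model with cluster weight $2$ and edge parameter $1-e^{-2\beta}$; see~\cite{Gr}. Each edge is closed with conditional probability at least $e^{-2\beta}$. Clusters that do not meet the boundary carry independent uniform signs $\sigma$.

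The following is a weak form of~\cite[Theorem 1.2]{Pi}. It applies for all $\beta>\beta_c$ by~\cite{Bo05}. The free and wired percolation probabilities both equal $m^*$ by~\cite{Bo06}.

\begin{thm*}[Pisztora, Bodineau]
For every $\gamma>0$ there exists $l$ such that, in a cube of side $\ell$, the following holds with probability tending to $1$ as $\ell\to\infty$, uniformly in the boundary conditions. Some cluster crosses the cube and has density within $\gamma$ of $m^*$, and the other clusters of diameter larger than $l$ have total density at most $\gamma$.
\end{thm*}

Let $Q$ be a cube of side $\ell$, and let $3Q$ be the concentric cube of side $3\ell$. Let $\mathcal L(Q)$ be the set of vertices joined inside $Q$ to the boundary of $Q$. We call $Q$ \emph{$\gamma$-good} if
\begin{enumerate}
\item[(G1)] $|\mathcal L(Q)|\le(m^*+\gamma)\ell^3$;
\item[(G2)] one cluster in $3Q$ has at least $(m^*-\gamma)\ell^3$ vertices in each of the $27$ subcubes;
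\item[(G3)] $|\sum_{v\in Q\setminus\mathcal L(Q)}\sigma(v)|\le\gamma\ell^3$.
\end{enumerate}
Otherwise $Q$ is \emph{bad}. In a good cube the average spin has absolute value at least $m^*-4\gamma$. If $\gamma<m^*/3$, then the clusters given by (G2) for two adjacent good cubes $Q,Q'$ intersect, because each contains more than half of $\mathcal L(Q)$.

\begin{lem}\label{lem:good}
Let $\gamma,q>0$, and let $\ell$ be large enough. For every random-cluster measure as above, and every family $\mathcal S$ of disjoint cubes of side $\ell$ whose triples lie in its domain, the probability that all cubes of $\mathcal S$ are bad is at most $q^{|\mathcal S|}$.
\end{lem}

\begin{proof}
Apply the theorem, with accuracy much smaller than $\gamma$ and $m^*$, to $3Q$ and to its $27$ subcubes. The dense cluster of each subcube is too large to lie outside the dense cluster of $3Q$, which gives (G2). Clusters of diameter at most $l$ contribute $O(l\ell^2)$ vertices to $\mathcal L(Q)$, which gives (G1). Chebyshev's inequality for the signs of the small clusters gives (G3). So $Q$ is good with probability tending to $1$, uniformly in the boundary conditions on $3Q$. Now select at least $|\mathcal S|/7^3$ cubes with disjoint triples, and condition successively.
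\end{proof}

\subsection{A layer of plus phase forces plus phase above it}
Let $\T_N=(\Z/N\Z)^2$. Let $\P_N$ be the zero-field Ising measure on $\T_N\times\{-M+1,\dots,M\}$ between the two plates, coupled with its random-cluster configuration. The latter has the wired law $\phi$, conditioned on the event $\mathcal D$ that the plates are not connected. Since $\phi(\mathcal D)\ge e^{-2\beta N^2}$, for cubes whose triples lie in the slab we have
\begin{equation}\label{eq:crude}
\P_N(\text{all cubes of $\mathcal S$ are bad})\le e^{2\beta N^2}q^{|\mathcal S|}.
\end{equation}

An \emph{$r$-interval} is a set of $r-1$ consecutive heights in $\{-M+1,\dots,M\}$. We write $I<I'$ if $I$ lies entirely below $I'$. Let $Y_I$ be the average spin in $\T_N\times I$.

\begin{lem}\label{lem:layer}
For every $\delta\in(0,m^*)$ there exist $\eta\in(0,\delta/2)$, $c>0$ and integers $\ell_0,r_0$ with the following property. If $r\ge r_0$ and $I<I'$ are $r$-intervals, then
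\[
\P_N\big(Y_I\ge m^*-2\eta,\ Y_{I'}\le m^*-\delta/2\big)\le e^{-cN^2}
\]
for all multiples $N$ of $\ell_0$ that are large enough in terms of $M$.
\end{lem}

\begin{proof}
\emph{Step 1: an estimate without conditioning.} Let $z$ be a height below $I'$. Let $B_z$ be the event that at most a fraction $m^*-\delta/5$ of $\T_N\times I'$ is joined to the upper plate by open paths at heights above $z$. We show that, for some $c_1=c_1(\delta)>0$,
\begin{equation}\label{eq:Bz}
\phi\big(B_z\mid\text{edges with both ends at heights}\le z\big)\le e^{-c_1N^2}.
\end{equation}
Take $\gamma=\delta/20$, a small $q$, and a side $\ell_1$ from Lemma~\ref{lem:good}, and let $\ell_1$ divide $N$. As $B_z$ is decreasing, it suffices to bound its probability under the free measure on $\T_N\times\{z+1,\dots,M+4\ell_1\}$, with the plane at height $M+1$ in the role of the plate. Consider the cubes of a grid of side $\ell_1$ whose triples lie in this domain. Their top layer lies above height $M$.

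Fix a layer $\mathcal W$ of these cubes inside $\T_N\times I'$, and number the layers upwards so that $\mathcal W$ is layer $0$. A \emph{bad cluster} is a $*$-connected component of the bad cubes in the layers from $\mathcal W$ to the top. Call $Q\in\mathcal W$ \emph{obstructed} if some bad cluster $\Gamma$ contains the cube $j$ layers above $Q$, for some $0\le j\le|\Gamma|$.

Suppose that $Q$ is not obstructed. Then no bad cluster meeting the vertical line through $Q$ reaches $\mathcal W$. For large $N$, none of them winds around the torus. The exterior $*$-boundary of a finite $*$-connected set is connected~\cite{DP,Ti}. Going around these clusters, we obtain a path of adjacent good cubes from $Q$ to the top layer. Hence at least $(m^*-\gamma)\ell_1^3$ vertices of $Q$ are joined to the plate.

The number $O$ of obstructed cubes is at most the total size of the bad clusters $\Gamma$ that come within $|\Gamma|$ layers of $\mathcal W$. There are at most $|\mathcal W|(s+1)C^s$ possible such sets of size $s$. Summing over families of disjoint sets and using Lemma~\ref{lem:good},
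\[
\E e^{O}\le\exp\Big(|\mathcal W|\sum_{s\ge1}(s+1)(Ceq)^s\Big)\le e^{\delta|\mathcal W|/40}
\]
when $q$ is small. So $O\le\delta|\mathcal W|/20$, except with probability $e^{-\delta|\mathcal W|/40}$. For large $r$, the layers $\mathcal W$ cover all but a fraction $\delta/20$ of $\T_N\times I'$. Since $(1-\delta/10)(m^*-\delta/20)>m^*-\delta/5$, a union bound over these layers gives~\eqref{eq:Bz}.

\smallskip\noindent\emph{Step 2: from spins to clusters.} Fix $\eta\le\delta/80$ with $10\beta\eta\le c_1/2$. Let $d^+$ and $d^-$ denote the densities, in a given set, of the clusters of the upper and lower plates. Inside a cube $Q$ these clusters lie in $\mathcal L(Q)$. Hence the average spin $X_Q$ of an $\eta$-good cube satisfies
\[
2d^+(Q)-m^*-2\eta\le X_Q\le m^*+2\eta-2d^-(Q).
\]
Use a grid of side $\ell_2$, where $\ell_2$ comes from Lemma~\ref{lem:good} with $\gamma=\eta$ and $2q^\eta\le e^{-1}$. Put $\ell_0=2\ell_1\ell_2$. Each of $\T_N\times I$ and $\T_N\times I'$ contains at least $rN^2/(2\ell_2^3)$ grid cubes whose triples lie in the slab. Let $r$ be large. By~\eqref{eq:crude} and a union bound, outside an event of probability $e^{-N^2}$, good cubes cover all but a fraction $2\eta$ of both sets. Then
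\[
Y_I\le m^*+8\eta-2d^-(\T_N\times I),\qquad Y_{I'}\ge2d^+(\T_N\times I')-m^*-8\eta .
\]
On the event in the lemma, this gives $d^-(\T_N\times I)\le5\eta$ and $d^+(\T_N\times I')\le m^*-\delta/5$.

\smallskip\noindent\emph{Step 3: cutting off the lower plate.} Let $U_z$ be the set of vertices at height $z$ joined to the lower plate by open paths at heights at most $z$. The conclusion of Step 2 implies that, for some $z\in I$, we have $|U_z|\le5\eta N^2$ and $B_z$ occurs. Condition on the edges with both ends at heights at most $z$. Closing the edges that go up from $U_z$ guarantees $\mathcal D$, so the conditional $\phi$-probability of $\mathcal D$ is at least $e^{-10\beta\eta N^2}$. By~\eqref{eq:Bz},
\[
\P_N\big(|U_z|\le5\eta N^2,\ B_z\big)\le e^{10\beta\eta N^2-c_1N^2}\le e^{-c_1N^2/2}.
\]
Summing over $z\in I$ finishes the proof.
\end{proof}

\section{Proofs of the results on the Ising interface}\label{sec:proofs}

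\subsection{The key lemma}

\begin{lem}\label{lem:key}
Let $0<\delta<m^*/2$. There exists $R_0$ such that, for all $M\ge1$, all $0\le\eps\le M^{-2}$ and all powers of two $R\ge R_0$, the following hold with $\nu_{M,\eps}$-probability at least $1-2e^{-\sqrt R}$.
\begin{enumerate}
\item[(i)] $|h(e_1)-h(0)|<R^4$.
\item[(ii)] For every $s\ge1$, both $\sum_{h(0)<z\le h(0)+s}\sigma(0,z)$ and $-\sum_{h(0)-s<z\le h(0)}\sigma(0,z)$ are at least $(m^*-2\delta)s-2R^4-4s^{1/4}$.
\end{enumerate}
\end{lem}

Take $\eta$ and $\ell_0$ from Lemma~\ref{lem:layer}, and let $r$ be large. We call $\{0,\dots,r\}^2$ the \emph{cell}. For an $r$-interval $I$, let $X_I$ be the average spin in the cube $\{1,\dots,r-1\}^2\times I$, and let $X_I(x)$ be the average spin in $\{x\}\times I$. A \emph{defect} is an event of one of the following types.
\begin{enumerate}
\item[(D1)] $\pm(X_I(x)-X_I)>\delta$, for a given sign, a given $I$ and a given $x$ in the cell.
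\item[(D2)] $|X_I|<m^*-\eta$ for all $I\subset J$, where $J$ is a given set of $\lceil r^4/2\rceil$ consecutive heights in the slab.
\item[(D3)] $X_I\ge m^*-\eta$ and $X_{I'}\le m^*-\delta$, for given $I<I'$.
\item[(D4)] $X_I\ge-m^*+\delta$ and $X_{I'}\le-m^*+\eta$, for given $I<I'$.
\end{enumerate}
Let $E$ be an event depending on the columns over the cell. Repeated reflection in the sides of the cell produces $n^2$ copies of $E$ covering $\{0,\dots,nr\}^2$. We write $E^{(n)}$ for their intersection.

\begin{lem}\label{lem:defect}
Let $N$ be the smallest multiple of $\ell_0$ exceeding $nr$. There exists $c=c(\delta)>0$ such that, for all large $r$, all $M$ and every defect $F$,
\[
\limsup_{n\to\infty}\P_N(F^{(n)})^{1/n^2}\le e^{-cr/\log r}.
\]
\end{lem}

\begin{proof}
(D1) Regard each column as one vector-valued spin on $\T_N$, with the vertical couplings absorbed in its single-site measure. Gaussian domination~\cite{FSS} states that if $f(\cdot,z)$ has zero sum for every $z$, then
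\[
\E_N\exp\Big(\sum_vf(v)\sigma(v)\Big)\le\exp\Big(\frac1{2\beta}\sum_z\mathcal E(f(\cdot,z))\Big).
\]
Here $\mathcal E(g)$ is the least energy of a flow on $\T_N$ with divergence $g$. Let $\sum f\sigma$ be the sum of the $n^2$ copies of $\pm(X_I(x)-X_I)$. Inside the cell there is a unit flow from $x$ to the uniform measure on $\{1,\dots,r-1\}^2$ with energy $O(\log r)$. Each edge lies in at most two cells, so $\sum_z\mathcal E(f(\cdot,z))\le Cn^2(\log r)/r$. On $F^{(n)}$ we have $\sum f\sigma\ge\delta n^2$, and the bound follows from Chernoff's inequality.

(D2) On $F^{(n)}$, a fixed family of at least $n^2r^3/4$ disjoint cubes of side $r-1$, with triples in the slab, contains no $\frac\eta4$-good cube. By~\eqref{eq:crude} with $q=\frac12$, the probability is at most $e^{2\beta N^2}2^{-n^2r^3/4}$.

(D3) The copies of the cube cover all but a fraction $2/r+o(1)$ of $\T_N\times I$. So $F^{(n)}$ implies the event in Lemma~\ref{lem:layer}, whose probability is at most $e^{-cn^2r^2}$.

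(D4) This follows from (D3) by the symmetry $\sigma(x,z)\mapsto-\sigma(x,1-z)$.
\end{proof}

When $M$ is large, defects do occur at some heights. We need to know that they are unlikely near the interface, whose position is random. The proof below ties together the positions of the interface in all copies of the cell, so that only one union bound over the position is needed.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Write $\nu=\nu_{M,\eps}$, and let $\osc(r)$ be the oscillation of $h$ on $\{0,\dots,r\}^2$. For $r^4\le2M$, define
\[
\mathcal B_r:=\big\{\osc(r)\le(2r)^4\big\}\cap\big\{\text{a defect occurs at heights within $(3r)^4$ of $h(0)$}\big\}.
\]

\emph{Step 1: $\nu(\mathcal B_r)\le e^{-\sqrt r}$ for large $r$.}
We can cover $\mathcal B_r$ by at most $r^C$ events $E$ of the following form. The event $E$ prescribes $h(y)-h(0)$ at each corner $y$ of the cell, and requires a given defect at a given position relative to $h(0)$. It depends only on the columns over the cell. Iterating~\eqref{eq:rp} gives $\nu(E)^{n^2}\le\nu(E^{(n)})$ when $n$ is a power of two.

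Adjacent copies of the cell share two corners. Hence, on $E^{(n)}$, the function $h$ takes the same value $a$ at all images of the origin. So $E^{(n)}\subset\bigcup_{|a|\le M}F_a^{(n)}$, where each $F_a$ is either empty or a defect at a fixed position.

Replacing the lateral boundary conditions by periodic ones, and removing the field, gives
\[
\nu(F_a^{(n)})\le e^{CMN+4\eps MN^2}\,\P_N(F_a^{(n)}).
\]
Take roots of order $n^2$ and let $n\to\infty$. Since $\eps Mr^2\le2$, Lemma~\ref{lem:defect} gives $\nu(E)\le e^{8-cr/\log r}$. The claim follows.

\smallskip\noindent\emph{Step 2: the structure in the absence of defects.}
Suppose that $\osc(r)\le(2r)^4$ and that $\mathcal B_r$ fails. Let $x$ be in the cell. Let $I'$ be an $r$-interval lying within $(3r)^4$ of $h(0)$ and above height $h(x)+r^4-r$. We claim that
\begin{equation}\label{eq:above}
X_{I'}(y)>m^*-2\delta>0\qquad\text{for every $y$ in the cell.}
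\end{equation}
Let $I_0$ be the $r$-interval starting at $h(x)+1$. By~\eqref{eq:height}, $X_{I_0}(x)\ge0$. As there is no defect (D1), $X_{I_0}\ge-\delta\ge-m^*+\delta$. As there is no defect (D2), some $I$ with $I_0<I<I'$ has $|X_I|\ge m^*-\eta$. As there is no defect (D4), $X_I$ is positive. As there is no defect (D3), $X_{I'}>m^*-\delta$. A second use of (D1) gives~\eqref{eq:above}. The symmetric statement holds below $h(x)$.

Now suppose that $h(y)\ge h(x)+r^4$ for some $x,y$ in the cell, and let $I'$ be the $r$-interval ending at $h(y)$. By~\eqref{eq:height}, $X_{I'}(y)\le0$, contradicting~\eqref{eq:above}. Therefore $\osc(r)<r^4$.

\smallskip\noindent\emph{Step 3: descent through the scales.}
With probability at least $1-2e^{-\sqrt R}$, the event $\mathcal B_r$ fails for every power of two $r\ge R$ with $r^4\le2M$. Assume this. The inequality $\osc(r)<r^4$ is trivial when $r^4>2M$. If it holds for $2r$, then $\osc(r)\le(2r)^4$, and it holds for $r$ by Step 2. So it holds for all powers of two $r\ge R$, which proves (i).

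For (ii), fix such an $r$ with $r^4<s$. Consider the heights $z$ in the slab with $r^4<z-h(0)\le\min\{(2r)^4,s\}$. Disjoint $r$-intervals cover all but at most $r$ of them, and~\eqref{eq:above} applies to each of these intervals with $x=y=0$. The spins above the slab equal $1$. Summing over $r$ gives the bound on the first sum. The second sum is handled in the same way.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:variance} and~\ref{thm:gff}}

\begin{proof}[Proof of Theorem~\ref{thm:variance}]
We prove the theorem for all the measures $\nu_{M,\eps}$ with $\eps\le M^{-2}$. The tail bound follows from Lemma~\ref{lem:key}(i). In particular, all moments of $h(e_1)-h(0)$ are bounded uniformly in $M$ and $\eps$.

Since $h(x)$ is a bounded function of the column over $x$, Lemma~\ref{lem:markov} gives (A1) and (A2). Let $H_n(x)$ be the conditional expectation of $h(x+ne_1)$ given the columns over the line $\{y:y_1=x_1\}$. By reflection in this line, it is also the conditional expectation of $h(x-ne_1)$. So the joint law of $(H_n)$ is invariant under $x_1\mapsto-x_1$. The identity in (A3) follows from the conditional independence in Lemma~\ref{lem:markov}. Thus $h$ is admissible, and Proposition~\ref{prop:general}(i) applies.
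\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gff}]
Each difference $H_n(x)-H_m(y)$ is bounded in $L^4$, uniformly in $M$. Given an interface state, pass to a further subsequence along which all these differences converge jointly in law. Invariance and reflection positivity pass to the limit. So does the identity in (A3), by uniform integrability. The last condition in (A1) follows from Theorem~\ref{thm:variance}. Hence the interface state is admissible, and Proposition~\ref{prop:general}(ii) applies.

For (i), let $f_N(x)$ be the integral of $F$ over $N^{-1}(x+[0,1)^2)$. Then $\|f_N\|_2=O(1/N)$, and $\|f_N\|_{-1}^2$ converges to $\frac1{2\pi}\iint F(x)F(y)\log\frac1{|x-y|}\,dx\,dy$. For (ii), use the test functions $(\one_x-\one_0)/\|\one_x-\one_0\|_{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:width}}
The equality in the theorem holds by symmetry. It suffices to prove the inequality with $10\delta$ in place of $\delta$, for $\delta<m^*/6$. We may assume that $L$ is large, since for bounded $L$ the statement is empty when $K$ is large. Set
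\[
M=L,\qquad\eps=L^{-4},\qquad\nu=\nu_{M,\eps},\qquad B=\{1,\dots,L^6\}^2,
\]
and let $m_z$ be the average spin in $B\times\{z\}$.

\smallskip\noindent\emph{Step 1: gravity fixes the sign of each layer.}
The restriction of $\nu$ to the columns over $B$ is at most $e^{CL^7}\nu^B$. By Lemma~\ref{lem:fold}(i),
\[
\nu(m_z\le-\delta)\le\exp(CL^7-2\delta L^8),\qquad1\le z\le M .
\]
By the symmetry of $\nu^B$, the same bound holds for $\nu(m_{1-z}\ge\delta)$. So, with probability at least $1-\delta$,
\begin{equation}\label{eq:signs}
m_z>-\delta\quad\text{and}\quad m_{1-z}<\delta\qquad\text{for all }z\ge1 .
\end{equation}

\smallskip\noindent\emph{Step 2: the height at the origin.}
Call $x$ \emph{regular} if, for all $s\ge s_0$, the $s$ spins of its column just above height $h(x)+\frac12$ have average at least $m^*-\delta$, and the $s$ spins just below have average at most $-m^*+\delta$. Call $x\in B$ \emph{typical} if it is regular and $|h(x)-h(0)|\le K_1\sqrt{\log L}$. By Lemma~\ref{lem:key}(ii) and the variance bound for $\nu_{M,\eps}$, we can choose $s_0$ and $K_1$, independently of $L$, so that each $x\in B$ is typical with probability at least $1-\delta^2$. By Markov's inequality, with probability at least $1-\delta$, all but a fraction $\delta$ of $B$ is typical.

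Let $A=(K_1\sqrt{\log L}+s_0)/\delta$, and suppose in addition that $h(0)\ge A$. For typical $x$ we then have $|h(x)-h(0)|\le\delta h(0)$ and $h(x)\ge s_0$, so
\[
\sum_{0<z\le h(0)}\sigma(x,z)\le-(m^*-\delta)h(x)+\delta h(0)\le-(m^*-3\delta)h(0).
\]
The average of $m_z$ over $0<z\le h(0)$ is thus at most $-m^*+5\delta<-\delta$, which contradicts~\eqref{eq:signs}. The case $h(0)\le-A$ is symmetric. Hence $\nu(|h(0)|\ge A)\le2\delta$.

\smallskip\noindent\emph{Step 3: the magnetization.}
Let $z\ge A/\delta$. With probability at least $1-3\delta$, the origin is regular and $|h(0)|\le\delta z$. In that case the average of $\sigma(0,z')$ over $-z<z'\le0$ is at most $-m^*+3\delta$. Taking expectations, and using the monotonicity and invariance in Lemma~\ref{lem:markov}, we obtain
\[
\nu(\sigma(x,1-z))\le-m^*+9\delta\qquad\text{for all }x\in\Z^2 .
\]
The map $\sigma(x,z)\mapsto-\sigma(x,1-z)$ takes $\nu$ to the minimal Gibbs measure $\nu^-$, so $\nu^-(\sigma(x,z))\ge m^*-9\delta$. Free lateral boundary conditions dominate minus ones. By Lemma~\ref{lem:fold}(ii), for $(x,z)\in\Lambda_L$,
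\[
\langle\sigma(x,z)\rangle^\pm_{L,\eps}\ge\liminf_{B'\uparrow\Z^2}\nu^{B'}(\sigma(x,z))\ge\nu^-(\sigma(x,z))\ge m^*-9\delta .
\]
Removing the field changes the left-hand side by $O(\eps|\Lambda_L|)=O(1/L)$. Since $A/\delta\le K\sqrt{\log L}$ for a suitable $K$, the theorem follows. \qed

\end{document}
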